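\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\eps}{\epsilon}
\newcommand{\hh}{{\textstyle\frac12}}
\newcommand{\ZKr}{Z^{\mathrm{Kr}}}
\newcommand{\ZLe}{Z^{\mathrm{Le}}}
\newcommand{\ZKo}{Z^{\mathrm{Kon}}}
\newcommand{\wh}{\operatorname{wh}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\tw}{\operatorname{tw}}
\newcommand{\tr}{\operatorname{tr}}

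\begin{document}

\title[The Duflo map and configuration space integrals]
{The Duflo map and equivariant configuration space integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A null-homologous knot in a rational homology sphere has two invariants with values in trivalent graphs whose edges are labelled by rational functions. One is the Garoufalidis--Kricker rational lift of the Kontsevich integral, defined by surgery. The other is Lescop's invariant, defined by equivariant intersections in configuration spaces. Lescop conjectured that they are equivalent.

We prove this for all such knots and in all degrees, by an explicit formula. The two invariants agree at two loops, but not at three. They differ by an invertible operator built from the Duflo factor and the Alexander polynomial. As a consequence, the Kontsevich integral of a knot is recovered from Lescop's invariant by means of the Duflo map.
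\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
In 2000, A.~Kricker \cite{Kr1} proved Rozansky's conjecture that the Kontsevich integral of a knot can be resummed, one loop order at a time, into rational functions. Garoufalidis and Kricker \cite{GK1} turned this resummation into an invariant $\ZKr(R,K)$, the \emph{rational lift}. It is defined for null-homologous knots $K$ in rational homology spheres $R$ (see \cite{Mo} for this generality). Its values are series of trivalent graphs whose edges carry \emph{beads}: rational functions of $t$ whose denominators are powers of the Alexander polynomial $\Delta(t)$. Graphs of degree $n$ have $2n$ vertices, so the connected ones have $n+1$ loops.

Lescop \cite{Le1,Le2} constructed an invariant $\ZLe(R,K)$ in the same space, by counting configurations of graphs in the knot complement. It is a mathematical form of Chern--Simons perturbation theory at an abelian flat connection. She conjectured that it is equivalent to $\ZKr$, and the comparison is among the open problems in her book \cite{Le3}. The known results come from finite type theory. Using work of Garoufalidis--Rozansky \cite{GR}, Lescop \cite{Le2} proved the equivalence for knots with $\Delta=1$ in integral homology spheres. Moussard \cite{Mo} showed that $\ZKr$ satisfies the same splitting formulas as $\ZLe$, and Audoux--Moussard \cite{AuM} studied universality in the lowest degree. These methods control only leading terms under surgery.

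In this paper we find the exact relation. Let $\Om$ be the wheels series, which is the diagrammatic Duflo factor. For a series $Y$ of beaded graphs, let $Y(te^h)$ be obtained by substituting $te^h$ for $t$, where $h$ stands for a new leg attached to the edge. Put
\begin{equation}\label{eq:D}
\mathsf{D}_\Delta Y=\Big\langle \Om,\
\exp\Big(-\hh\wh\log\big(\Delta(t)^{-1}\Delta(te^h)\big)\Big)\,Y(te^h)\Big\rangle_h .
\end{equation}
Here $\wh$ closes an edge into a wheel, and the bracket glues the legs of $\Om$ to the $h$-legs.

\medskip
\noindent{\bf Theorem A.} {\it For every null-homologous knot $K$ in a rational homology sphere $R$,}
$$\ZKr(R,K)=\mathsf{D}_\Delta\,\ZLe(R,K).$$
\smallskip

The operator $\mathsf D_\Delta-1$ raises the degree by at least two. This gives Lescop's conjecture, and it also shows that ``equivalent'' cannot be improved to ``equal''.

\medskip
\noindent{\bf Theorem B.} {\it Two pairs $(R,K)$ with the same Alexander polynomial have the same $\ZLe$ up to degree $n$ if and only if they have the same $\ZKr$ up to degree $n$. The two-loop parts of $\ZLe$ and $\ZKr$ always coincide. Their parts of degree two differ for every knot in $S^3$ with $\Delta''(1)\neq0$.}
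\medskip

The Kontsevich integral $Z(R,K)$ (the LMO invariant, if $R\ne S^3$) is obtained from $\ZKr$ by putting $t=e^x$, multiplying by a one-loop factor, and applying the Poincar\'e--Birkhoff--Witt symmetrization $\chi$. For $\ZLe$, the symmetrization has to be replaced by the Duflo map $\Upsilon=\chi\circ\partial_\Om$.

\medskip
\noindent{\bf Theorem C.} {\it For a zero-framed knot $K$ in an integral homology sphere $R$,}
$$Z(R,K)=\langle\Om,\Om\rangle^{-1}\,
\Upsilon\Big(\Om\,\exp\big(-\hh\wh\log\Delta(e^x)\big)\,\ZLe(R,K)(e^x)\Big).$$
\smallskip

These results rest on a surgery formula. Present $(R,K)$ by surgery on a link $L$ in the complement of the unknot, and cut $L$ open along a spanning disk to obtain a tangle $T$.

\medskip
\noindent{\bf Theorem D.} {\it In the notation of Section \ref{sec:diag},
$$\ZLe(R,K)=C_+^{-n_+}C_-^{-n_-}\ \I_L\big(\cl\ZKo(T)\big).$$
That is, $\ZLe$ is the normalized \AA rhus integral of the beaded trace of the Kontsevich integral of $T$.}
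\medskip

One step of our argument is taken from the work of Alekseev and Meinrenken \cite{AM} on the non-commutative Chern--Weil homomorphism. They prove the Duflo theorem without computing with the Duflo factor, by a rigidity property: two homomorphisms of $\g$-differential spaces from the Weil algebra to a locally free $\g$-differential algebra are homotopic as soon as they agree on the unit. The homotopy gives a Duflo theorem for diagrams that are not invariant, and this is what leads from Theorem A to Theorem C. The proof of Theorem D has a similar pattern to their argument. The integrals over a solid torus deform $\chi$ by terms that we cannot compute. We show that the resulting surgery formula is determined by its effect on the trivial manifold, so that these terms are never needed.

Other ingredients also have precedents. Propagators built from a connection are due to Bott--Cattaneo \cite{BC}. Our normal form near a torus refines the normalizations of Kuperberg--Thurston \cite{KT} and Lescop \cite{Le2,Le3}, and the gluing formula is in the spirit of \cite{CMR}. The interpretation of the integrals as averaged counts is that of \cite{Po}. A wheeled version of the rational lift was introduced, for other purposes, in \cite{GK2}.

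\section{Beaded diagrams}\label{sec:diag}
In this Section we collect the algebra that we need. General references are \cite{BGRT,BLT,GK1}.

\subsection{Conventions and notation}
We work over $\R$. Normalize $\Delta$ by $\Delta(t^{-1})=\Delta(t)$ and $\Delta(1)=1$. Let $\Lambda=\R[t^{\pm1},\Delta^{-1}]$, with involution $\bar f(t)=f(t^{-1})$.

A \emph{diagram} is a vertex-oriented uni-trivalent graph, possibly with loops, whose oriented edges carry beads from $\Lambda$. Each leg either lies on an oriented $1$-manifold, the skeleton, or is \emph{free} and has a color. Diagrams are linear in the beads, and reversing an edge conjugates its bead. Multiplying the three beads pointing to a vertex by $t$ does not change the diagram. We impose AS, and also IHX and STU at edges with bead $1$. The degree is half the number of vertices, and all spaces are completed by degree. A diagram is \emph{unbeaded} if all beads are $1$.

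A \emph{strut} is a component consisting of one edge with two free legs. We write $f\,xy$ for the strut with bead $f$ and colors $x,y$. Products are disjoint unions, and $\langle\cdot,\cdot\rangle_x$ is the sum over all ways of gluing all $x$-legs of one argument to all $x$-legs of the other. The symmetrization $\chi_x$ is an isomorphism that trades the color $x$ for an interval. A series on intervals is \emph{group-like} if $\chi^{-1}$ takes it to the exponential of a series of connected diagrams.

Unbeaded diagrams on one interval are central, and $\#$ denotes their insertion into a skeleton component. Examples are the isolated chord $c$ and the Kontsevich integral $\nu$ of the unknot.

\subsection{Gaussian integration}
Let $A$ be an invertible Hermitian $m\times m$ matrix over $\Lambda$. For a series $G$ with colors $x_1,\dots,x_m$, let $G^\circ$ be the sum of its terms without struts, and put
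$$\int G=\Big\langle\exp\big(-\hh\textstyle\sum(A^{-1})_{ij}\,x_ix_j\big),\,G^\circ\Big\rangle .$$
This map is \emph{linear}. Its part of degree $n$ depends only on the terms of $G$ of degree $\le4n$. We call $G$ \emph{Gaussian} if $G=\exp(\frac12\sum A_{ij}x_ix_j)\,G^\circ$.

A \emph{differential operator} in $x$ is an unbeaded series $P$ without struts, with colors $x$ and $\partial$. It acts by gluing all its $\partial$-legs to distinct $x$-legs of the argument. Such operators form an algebra and preserve Gaussians. By the Campbell--Hausdorff formula, $G\mapsto\chi_x^{-1}(\nu\#\chi_xG)$ is one of them.

We use the following standard forms of integration by parts \cite{BGRT,GK1}.
\begin{enumerate}
\item[(G1)] If $G$ is Gaussian and $P$ is a differential operator in $x_i$, then $\int PG=\int P^\flat\, G$. The series $P^\flat$ is obtained by gluing the $\partial$-legs of $P$ to its own $x_i$-legs, with a sign for each. It does not depend on $A$.
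\item[(G2)] Let $G$ be Gaussian, and let $\xi$ be a series of connected diagrams with one extra leg. Attach the extra leg of $\chi(\xi G)$ at the beginning, or at the end, of the $i$th interval. The two results have the same image under $\int\circ\chi^{-1}$, since their difference is a divergence.
\item[(G3)] If the $i$th interval is obtained by joining two intervals of a group-like series, the integral of the resulting Gaussian does not depend on the order of joining.
\end{enumerate}

Suppose the intervals of the skeleton are divided into two sets $L$ and $L'$, with $|L|=m$. We write
$$\I_L(Z)=\int\chi_L^{-1}(\nu\# Z),$$
where $\nu$ is inserted on each interval of $L$, and the intervals of $L'$ are closed to circles. Let $C_\pm$ be the value of $\I_L$ on the Kontsevich integral of the $\pm1$-framed unknot.

\subsection{The Duflo map}
Let $w_{2n}$ be the wheel with $2n$ legs, and
$$\Om=\exp\sum b_{2n}w_{2n},\qquad \sum b_{2n}x^{2n}=\hh\log\frac{\sinh(x/2)}{x/2}.$$
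The operator $\partial_\Om$ glues all legs of $\Om$ to legs of its argument, and $\Upsilon=\chi\circ\partial_\Om$. By \cite{BLT} one has $\nu=\chi\Om$ and $\partial_\Om\Om=\langle\Om,\Om\rangle\Om$. Hence
\begin{equation}\label{eq:nu}
\nu=\langle\Om,\Om\rangle^{-1}\Upsilon(\Om).
\end{equation}

\begin{proposition}\label{prop:duflo}
Let $D,E$ be unbeaded series. Suppose all legs of $E$ have color $y$, while $D$ may have other colors as well. Then
$$\Upsilon_y(DE)=\Upsilon_y(D)\#\Upsilon(E)$$
after the interval $y$ is closed to a circle.
\end{proposition}

\begin{proof}
Let $\g$ be a quadratic Lie algebra with dual bases $e_a,e^a$. Let $\Q\colon W\g\to\mathcal W\g=U\g\otimes\operatorname{Cl}(\g)$ be the non-commutative Chern--Weil map of \cite{AM}. It is a homomorphism of $\g$-differential spaces, and on horizontal elements it is the Duflo map $S\g\to U\g$.

For invariant $E\in S\g$, the homomorphisms $w\mapsto\Q(wE)$ and $w\mapsto\Q(w)\Q(E)$ agree on the unit. By the rigidity theorem of \cite{AM}, their difference is $d\psi+\psi d$, where $\psi$ is odd and commutes with contractions and Lie derivatives.

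Let $w\in S\g$. Odd horizontal elements vanish, so $\psi(w)=0$ and $dw=\sum e^aL_{e_a}w$. Since $\sum[e_a,e^a]=0$, we get
$$\Q(wE)-\Q(w)\Q(E)=\sum L_{e_a}\psi(e^aw).$$
Project equivariantly to $U\g$. The right side becomes $\sum[e_a,\psi^a(w)]$ with $\psi^a(w)\in U\g$.

The homotopy $\psi$ is built from the Koszul homotopy, convolution products and a geometric series. Like $\Q$, it involves only the bracket, the scalar product and permutations of tensor factors. The argument therefore applies to the universal quadratic Lie algebra, whose morphisms are diagrams; see \cite{Kr2} for this form of the theory, including the identification of $\Q$ with $\Upsilon$. A commutator $\sum[e_a,\psi^a]$ moves a leg from one end of the interval to the other, so it vanishes on the circle.
\end{proof}

\subsection{The rational lift}\label{sub:lift}
Let $X_0=\C\times\R/\Z$ be the complement of the unknot. A \emph{null link} in a knot complement is a framed oriented link whose components lift to the infinite cyclic cover. We choose such lifts, and a base point on each component.

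Every pair $(R,K)$ arises by surgery on a null link $L\subset X_0$ \cite{GK1,Mo}. The equivariant linking matrix $A$ of $L$ has as determinant a non-zero multiple of $\Delta$. Let $n_\pm$ be the numbers of positive and negative eigenvalues of $A(1)$.

Cut $L$ along a horizontal plane that contains the base points. This gives a tangle $T$ with $k$ endpoints on each side. We choose the lifts to start in sheet $0$. For a diagram $D$ on $T$, define $\cl D$ as follows. Rejoin the strands with a bead $t^{\pm1}$ at each junction, according to its direction. Then push the beads onto the legs, and keep the components open at the base points. The rational lift is
\begin{equation}\label{eq:kr}
\ZKr(R,K)=C_+^{-n_+}C_-^{-n_-}\ \I_L\big(\cl(\ZKo(T)\,\nu^{(k)})\big),
\end{equation}
where $\ZKo$ is the framed Kontsevich integral and $\nu^{(k)}$ is the cable of $\nu$ on the $k$ strands.

The factor $\nu^{(k)}$ is important for us. In \cite{Kr1,GK1} the tangle is closed up inside $\R^3$, by $k$ nested cups and $k$ nested caps. Their product is $\nu^{(k)}$, because the zigzag identity makes it inverse to the cable of the contracted associator $\nu^{-1}$.

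For integral homology spheres, Kricker's formula \cite{Kr1,GK1} reads
\begin{equation}\label{eq:hair}
\chi^{-1}Z(R,K)=\Om\,\exp\big(-\hh\wh\log\Delta(e^x)\big)\,\ZKr(R,K)(e^x).
\end{equation}

\section{Equivariant configuration space integrals}\label{sec:conf}
In this Section we set up Lescop's invariant in terms of differential forms, and extend it to null links. We allow connections in place of parallelizations, because a parallelization need not survive a surgery.

\subsection{Propagators}
Let $X=R\setminus K$. Identify its end with $\{|z|\ge1\}\times\R/\Z\subset X_0$, so that vertical circles are meridians and horizontal circles are preferred longitudes. Extend the vertical coordinate to a map $u\colon X\to\R/\Z$, and put $z=0$ off the end.

Let $\cL$ be the flat bundle with fiber $\Lambda$ and monodromy $t$ defined by $u$. Since $\Delta$ is invertible, duality gives
\begin{equation}\label{eq:van}
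H^j_c(X;\cL)=0\qquad(j\le2).
\end{equation}
Let $C_2(X)$ be the blow-up of $X\times X$ along the diagonal. Its boundary is the sphere bundle $SX$. Forms on $C_2(X)$ will have coefficients in $\operatorname{Hom}(\cL_p,\cL_q)$, and are locally finite sums of real forms times elements of $\Lambda$. Such a form $\om$ is \emph{odd} if exchanging $p$ and $q$ takes it to $-\bar\om$.

A \emph{Gauss form} is a closed $2$-form $g$ on the blow-up of $\R^3=\C\times\R$ at $0$ with the following properties. It has flux one and is odd under $-1$. Its support is proper over $\C$. Finally, $g\wedge d\arg z=0$. One example is the radial pull-back of an odd form of integral one on $S^2$ that vanishes near the poles. Another is
$$\frac1{4\pi}\,d\arg z\wedge d\Big(\zeta(u)\frac{u}{\sqrt{|z|^2+u^2}}+(1-\zeta(u))\operatorname{sign}u\Big),$$
where $\zeta$ is an even bump function equal to $1$ near $0$. This one restricts to the round form on the boundary sphere.

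Choose a smooth cutoff $\varkappa(z,z')\in[0,1]$, equal to $1$ near $\{|z|\ge|z'|\}$ and to $0$ on $\{|z|\le|z'|/2\}$. If $p$ or $q$ has $|z|\ge2$, put
$$U(p,q)=\big(\varkappa(z_q,z_p)z_q-\varkappa(z_p,z_q)z_p,\ u_q-u_p\big),
\qquad \om_\infty=\sum_{j\in\Z}t^j\,\big(U+(0,j)\big)^*g,$$
using local lifts of $u$.

We consider two types of boundary forms $\eta$ on $SX$.
\begin{enumerate}
\item[(R)] The form $g$ is round on the boundary sphere, and $\nabla$ is a metric connection on $TX$, standard far out on the end. Then $\eta$ is the Chern--Weil image of the closed $SO(3)$-equivariant extension $\frac1{4\pi}(\text{area}+\langle\xi,\cdot\rangle)$ of the round form.
\item[(P)] We fix a parallelization of $X$, standard far out on the end. Then $\eta$ is the pull-back of the boundary value of $g$.
\end{enumerate}
In both cases $\eta$ is closed, has fiber integral one, and is odd under the antipode.

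\begin{definition}
A \emph{propagator} is a closed odd $2$-form $\om$ on $C_2(X)$ that equals $\om_\infty$ outside a compact set and restricts to $\eta+\tau$ on $SX$, where $\tau$ is pulled back from $X$.
\end{definition}

A \emph{family} of propagators is a closed form on $[0,1]\times C_2(X)$ with the same properties, for data depending on $\lambda\in[0,1]$. Two Gauss forms are joined by $g_0+d(\lambda\gamma)$, where $\gamma$ is an odd, properly supported primitive of $g_1-g_0$. In case (R) we take $\gamma$ to vanish on the boundary sphere. In case (P) we keep the parallelization fixed.

\begin{lemma}\label{lem:exist}
Propagators exist. Any two of the same type are joined by a family.
\end{lemma}

\begin{proof}
Consider the compactly supported forms on $C_2(X)$ whose restriction to $SX$ is pulled back from $X$. By the five lemma, this complex computes the twisted cohomology $H_c^*(X\times X)$. By \eqref{eq:van} and the K\"unneth formula over $\Lambda$, it vanishes in degrees $\le4$.

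Choose any odd form with the prescribed values. Its differential lies in our complex, so we may subtract an odd primitive. For families, the obstruction lies in $H^2_c(X\times X)=0$.
\end{proof}

\subsection{The integrals}
Let $L\subset X$ be a null link with components $K_j$, cut open at the base points. For a graph $\Gamma$ with legs on $L$, let $C(\Gamma)$ be its usual compactified configuration space \cite{BT,Le3}. Put
$$Z(X,L;\om)=\sum_\Gamma\frac1{|\operatorname{Aut}\Gamma|}\int_{C(\Gamma)}\bigwedge_e\om_e .$$
Here $\om_e$ is the pull-back of $\om$ by the ends of $e$, or of $\tau$ if $e$ is a loop. Its coefficient in $\Lambda$ becomes the bead of $e$.

Signs are as in \cite{Le3}. Each coordinate of a vertex corresponds to a half-edge, and $C(\Gamma)$ is oriented by listing the half-edges edge by edge. By Fubini's theorem the series is group-like. Convergence follows from the next lemma.

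\begin{lemma}\label{lem:supp}
Suppose $L$ lies in $\{|z|<\rho\}$, and $\om=\om_\infty$ whenever one point has $|z|\ge\rho$. Let $\Gamma$ have $r$ vertices, and let $\rho'>2^r\rho$. Then the integrand vanishes wherever some vertex has $|z|\ge\rho'$. In a family, it pulls back to zero on the hypersurface where a given vertex has $|z|=\rho'$.
\end{lemma}

\begin{proof}
There is a set $S$ of vertices, containing the given one, with $|z|>\rho$ on $S$, such that every other vertex has $|z|<\frac12\min_S|z|$. The forms of the edges inside $S$ are annihilated by contraction with the vertical translation of $S$. The form of an edge leaving $S$ is a multiple of $d\arg z$ at its end in $S$.

The integrand thus has a factor of degree $3|S|$, in the $3|S|$ coordinates of $S$, that is annihilated by a non-zero vector field. Hence it vanishes. In a family, $d\lambda$ may take the place of $d\arg z$. The extra coordinate is offset by the condition $|z|=\rho'$.
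\end{proof}

Let $K_j'$ be the parallel of $K_j$. The equivariant self-linking number is $\int_{K_j\times K_j'}\om$. It exceeds the integral of $\om$ over pairs of distinct points of $K_j$ by the integral of $\eta$ over an annulus in $SX|_{K_j}$. We denote this real number by $\tw_j$. It depends only on $\eta$ and on the framed curve.

\subsection{Variation}
\begin{proposition}\label{prop:var}
In a family of propagators,
$$\frac{dZ}{d\lambda}=\Big(\beta_\lambda+\sum_j\alpha_{j,\lambda}\#_j\Big)Z+\text{differences as in {\rm (G2)}},$$
where $\beta_\lambda$ and $\alpha_{j,\lambda}$ are series of connected unbeaded diagrams.
\begin{enumerate}
\item In case {\rm(R)}, $\alpha_{j,\lambda}=-\frac12\frac{d\tw_j}{d\lambda}\,c$. Moreover $\int\beta_\lambda\, d\lambda=\beta\int_{[0,1]\times X}p_1(\nabla)$ for a universal series $\beta$.
\item In case {\rm(P)}, $\beta_\lambda=0$. The series $\alpha_{j,\lambda}$ depends only on the forms on $S^2$ and on the curve traced in $S^2$ by the tangent of $K_j$.
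\end{enumerate}
\end{proposition}

\begin{proof}
We apply Stokes' theorem as in \cite{BT,BC,Le3}, on the part $|z|\le\rho'$. The outer faces vanish by Lemma \ref{lem:supp}. The faces where a leg reaches a base point give the differences (G2).

On the face where a set $S$ of vertices collides, each edge inside $S$ carries $\eta+\tau$. Expand the product. For each term, let $\Gamma_S$ be the graph on $S$ formed by the edges that carry $\eta$. The remaining forms do not depend on the relative positions in $S$. There are four cases.

(i) The set $S$ consists of two adjacent legs with no edge, or $\Gamma_S$ is a single edge with a trivalent end. These terms cancel by STU and IHX.

(ii) Otherwise, suppose $\Gamma_S$ is disconnected, or some trivalent vertex has only one edge in $\Gamma_S$. We can translate a component, or slide that vertex, without changing any edge direction. So the term vanishes.

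(iii) Suppose a trivalent vertex $p$ has exactly two edges in $\Gamma_S$, leading to $p_1$ and $p_2$. Kontsevich's involution $p\mapsto p_1+p_2-p$ reverses the orientation and preserves the integrand. So the term vanishes.

(iv) In the remaining case, $\Gamma_S$ is a whole component of $\Gamma$, and it is unbeaded. These terms define $\beta_\lambda$ and $\alpha_{j,\lambda}$.

In case (P), the fiber integrals in (iv) are pulled back from $[0,1]$ for components without legs, and from $[0,1]\times S^2$ for components with legs. This gives (2).

In case (R), they are Chern--Weil images of equivariant fiber integrals. For components without legs we get an invariant quadratic polynomial on $\mathfrak{so}(3)$, hence a multiple of $p_1$. For components of degree $n$ with legs we get an equivariant $2$-form $\alpha_n$ on $S^2$, evaluated on the tangent of $K_j$. By Proposition \ref{prop:anom} below, only the chord contributes. Its coefficient is fixed by the invariance of the self-linking number.
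\end{proof}

\begin{proposition}\label{prop:anom}
The equivariant form $\alpha_n$ vanishes for $n\ge2$.
\end{proposition}

The integral of $\alpha_n$ over $S^2$ is the Bott--Taubes anomaly, whose vanishing in low degrees is due to Poirier and Lescop (see \cite{Le0}). We need the statement in all degrees, and prove it in the Appendix.

Let $Y$ be an oriented cobordism from $X_0$ to $X$ that is a product on the end. Extend the flat connection of $X_0$ and $\nabla$ over $Y$, and put $P(X,\nabla)=\int_Yp_1-3\operatorname{sign}Y$. By the signature theorem, this does not depend on $Y$. For data of type (R), define
$$\hat Z(X,L)=e^{-P(X,\nabla)\beta}\prod_je^{\tw_jc/2}\#_j\,Z(X,L;\om),\qquad
\ZLe(R,K)=\hat Z(X,\emptyset).$$
The strut part of $\chi^{-1}\hat Z$ is given by the equivariant linking matrix. Lemma \ref{lem:exist}, Proposition \ref{prop:var} and (G2) now imply:

\begin{corollary}\label{cor:inv}
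Let $L\cup L'$ be a null link such that the equivariant linking matrix of $L$ is invertible. Then $\I_L\hat Z(X,L\cup L')$ does not depend on the data or on the propagator. In particular, $\ZLe(R,K)$ is an invariant.
\end{corollary}

\begin{remark}
Lescop \cite{Le1,Le2} uses data of type (P), and assigns to each edge its own propagator, given by a Poincar\'e dual chain. By Proposition \ref{prop:var}(2), data of type (P) give the same value of $\ZLe$. In each degree this value is a constant polynomial on an affine space of propagators. By polarization, different edges may therefore carry different propagators. The passage from transverse chains to dual forms is the usual one \cite{Le3}. We do not repeat it, and take the de Rham form as the definition.
\end{remark}

\section{Links in the solid torus}\label{sec:solid}
In this Section we evaluate the integrals for $X=X_0$. Extend a tangle $T$ by vertical half-lines. For an odd $2$-form $f$ of integral one on $S^2$, let $Z(T;f)$ be the ordinary configuration space integral of $T$ in $\R^3$, with $f$ pulled back by the edge directions. These integrals converge absolutely \cite{Le3}. Let $f_0$ be the round form.

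We use the following comparison. By Poirier and Lescop \cite{Po,Le0,Le3}, $Z(T;f_0)$ extends, after a framing correction, to a monoidal functor on parenthesized framed tangles that is compatible with cabling. If the anomaly vanishes in degrees $\ge2$, as it does by Proposition \ref{prop:anom}, this functor has the same braiding and framing factor as $\ZKo$. By Le--Murakami \cite{LM}, the two associators then differ by a twist, and the two functors are conjugate.

The twist is built degree by degree, by writing the leading difference of the associators as a coboundary. Both associators are group-like, so this difference is connected. The coboundary operator preserves the number of components of a symmetrized diagram. Hence the twist can be chosen group-like. If $T$ has the same endpoints on both sides, we conclude that
\begin{equation}\label{eq:conj}
Z(T;f_0)=F^{-1}\,\ZKo(T)\,F
\end{equation}
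with $F$ group-like, up to factors $e^{rc}$, $r\in\R$, on the components.

\begin{proposition}\label{prop:solid}
Let $L\cup L'\subset X_0$ be as in Corollary \ref{cor:inv}, and let $T$ be the tangle obtained by cutting it. Then
$$\I_L\hat Z(X_0,L\cup L')=\I_L\big(\cl\ZKo(T)\big).$$
\end{proposition}

The radial pull-back of $f_0$ is not a Gauss form, since it would produce infinitely many powers of $t$. We therefore compare the two sides for generic edge directions, and then average.

\begin{proof}
\emph{Step 1: a supply of propagators.} Take $\varkappa$ homogeneous of degree zero. Let $U_\rho$ be a convex combination of $q-p$ and $U(p,q)$. Its weight is a fixed cutoff function of $(|z_p|^2+|z_q|^2)/\rho^2$, so that $U_\rho=q-p$ if this number is $\le1$, and $U_\rho=U$ if it is $\ge4$. Put $U_\infty=q-p$. Choose the cutoffs to be definable in the o-minimal structure $\R_{\exp}$ \cite{Wi}.

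Close $T$ up by vertical strands in $\C\times\R/\ell\Z$, which is $X_0$ after a dilation. If $f$ vanishes near the poles, then
$$\om_f=\sum_jt^j\big(U_\rho+(0,j\ell)\big)^*f$$
is a propagator of type (P), with $\tau=0$. Join it to a propagator with round boundary value. By Proposition \ref{prop:var}(2), this produces a factor $\gamma_j(f)$ on the $j$th component, independent of $\rho$ and $\ell$. The same faces govern the variation of the ordinary integral of a lift $\tilde K_j\subset\R^3$ \cite{Le3}. Hence
\begin{equation}\label{eq:gamma}
\gamma_j(f)=Z(\tilde K_j;f)\,Z(\tilde K_j;f_0)^{-1}.
\end{equation}

Let $\gamma(f)$ denote the insertion of $e^{\tw_jc/2}\gamma_j(f)^{-1}$ on each component, with $\tw_j$ computed for $f_0$. By Proposition \ref{prop:var} and (G2),
\begin{equation}\label{eq:const}
\I_L\big(\gamma(f)\,Z(X_0,L\cup L';\om_f)\big)=\I_L\hat Z(X_0,L\cup L')
\end{equation}
for all such $f$, $\rho$ and $\ell$. We compare this with
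$$J(f)=\I_L\big(\gamma(f)\,\cl Z(T;f)\big).$$
Fix a degree. Then only finitely many graphs occur, and both expressions are polynomials in $f$ of degree at most some $d$. Their polarizations at $f_1,\dots,f_d$ are given by integrals in which the edges carry distinct forms $f_i$. The polarization of \eqref{eq:const} is still constant.

\emph{Step 2: generic directions.} We define a closed set $\Sigma\subset(S^2)^d$ of measure zero. A point of $(S^2)^d$ prescribes directions for the edges of any graph whose edges are oriented and injectively labelled by $1,\dots,d$. The set $\Sigma$ consists of the points with a coordinate at a pole, together with two kinds of points for each labelled graph.

First, consider configurations of a connected component whose legs, if any, lie on the vertical lines through the endpoints of $T$. By vertical translation invariance, their directions form a semialgebraic set of positive codimension. We include its closure.

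Second, let $S$ be a non-empty set of trivalent vertices. To a configuration of $S$ off the vertical axis, associate the directions of $U_1$ (or of $U_\infty$) along the edges inside $S$. Also associate the angle $\arg z$ at the end in $S$ of each edge leaving $S$. This is a definable map to a manifold of dimension $3|S|$, and it is invariant under vertical translation. So the closure of its image has positive codimension. We include the points whose directions and horizontal angles lie in this closure.

\emph{Step 3: comparison.} Suppose the product of the supports of $f_1,\dots,f_d$ misses $\Sigma$. Consider configurations in $\R^3$, with legs in a fixed vertical cylinder, whose $U_\rho$-directions lie in these supports. We claim that $|z|$ is bounded on them, uniformly for all large $\rho\le\infty$.

If not, take a sequence with $\rho\to\infty$ along which $|z|\to\infty$ on a non-empty set $S$, while $|z|$ stays bounded on the other vertices. Along an edge leaving $S$, the horizontal part of $U_\rho$ is $\pm z+O(1)$, where $z$ belongs to the end in $S$. Rescaling by $\rho$ shows that the directions accumulate in $\Sigma$. This is a contradiction.

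Fix $\rho$ so large that $U_\rho=q-p$ on these configurations. By Lemma \ref{lem:supp}, the integrand in $\C\times\R/\ell\Z$ has bounded horizontal support, uniformly in $\ell$. Since the supports of the $f_i$ avoid the poles, the edges have bounded height. For large $\ell$, each component of a contributing configuration therefore lifts to $\R^3$, and the claim applies to it.

By the first condition in Step 2, each component has a leg on the non-vertical part of $T$. So it stays away from the cut. It follows that the polarizations of $Z(X_0,L\cup L';\om_f)$ and of $\cl Z(T;f)$ at $f_1,\dots,f_d$ are equal.

\emph{Step 4: averaging.} By \eqref{eq:gamma} and the area formula, the polarization of $J$ is given by an integrable kernel on $(S^2)^d$. We may take it to be even in each variable. By Step 3 and \eqref{eq:const}, the kernel is constant almost everywhere off $\Sigma$. Hence $J(f_0)=\I_L\hat Z(X_0,L\cup L')$.

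Now substitute \eqref{eq:conj}. The factors $e^{rc}$ cancel against $\gamma(f_0)$, since both sides have strut part given by the linking matrix. By (G3) we may move $F$ across the cut. This shifts the sheets of all its legs by one, which does not change it. So it cancels against $F^{-1}$.
\end{proof}

\section{Cutting along tori}\label{sec:cut}
In this Section we separate the contribution of the surgery tori from that of their complement. We insert long necks, and choose propagators that have finite rank across them.

\subsection{The neck}
Let $\T=\R^2/\Z^2$, with coordinate $1$-forms $a,b$, and let $v=b\wedge a$. Orient $\T\times\R$ by $v\wedge ds$, and give it the flat connection. We write $a\boxtimes b$ for $a(p)\wedge b(q)$.

There is a closed $2$-form on $(\T\times\R)\setminus0$, odd under $-1$, that is round near $0$ and equals $\pm v/2$ for $\pm s\ge1$. Indeed, the only obstruction is the total flux, which is zero. Pull this form back by $q-p$, and add $\frac12(v(q)-v(p)+a\boxtimes b+b\boxtimes a)$. The result is a closed odd form $\om_\T$ with round boundary value. It is annihilated by contraction with the simultaneous translation in $s$, and
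$$\om_\T=a\boxtimes b+v(q)\qquad\text{for }s(q)\ge s(p)+1.$$

\subsection{The pieces}
Let $V$ and $V'$ be open solid tori with neck $\T\times[0,\infty)$, such that $a$ extends to a closed form on $V$, and $b$ to a closed form on $V'$. Put $s=0$ off the neck. Fix connections that are standard on the necks.

Let $L\cup L'\subset X_0$ be as in Corollary \ref{cor:inv}, with $L=K_1\cup\dots\cup K_m$ and linking matrix $A$. The manifold $N=X_0\setminus L$ has $m$ necks $\T\times(-\infty,0]$, on which $a$ and $b$ are dual to the framing longitude and to the meridian. Let $s_i$ be the coordinate on the $i$th neck, extended by zero. Choose $u$ constant on each neck, and a connection that is standard there. Attaching copies of $V$ to $N$ gives back $X_0$. Attaching copies of $V'$ gives the surgered manifold $X_L$.

\begin{lemma}\label{lem:pieces}
After shifting the origins of the necks, there are closed odd forms $\om_V,\om_{V'},\om_N$, with boundary values of type {\rm(R)}, that have the following properties.
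\begin{enumerate}
\item The real form $\om_V$ equals $\om_\T$ on the neck. It equals $a\boxtimes b+v(q)$ for $s(q)\ge s(p)+1$.
\item The real form $\om_{V'}$ equals $\om_\T-a\boxtimes b-b\boxtimes a$ on the neck. It equals $-b\boxtimes a+v(q)$ for $s(q)\ge s(p)+1$.
\item The form $\om_N$ equals $\om_\infty$ if one point has large $|z|$. It equals $\delta_{ij}\om_\T+A_{ij}\,a\boxtimes a$ for $p,q$ in the necks $i,j$. It equals $a\boxtimes b_i+v_i(q)$ for $s_i(q)\ge s_i(p)+1$.
\end{enumerate}
Here $b_i$ and $v_i$ are closed $\cL$-valued forms on $N$. On the $j$th neck, $b_i=\delta_{ij}b+A_{ij}a$ and $v_i=\delta_{ij}v$. For large $|z|$, $b_i=0$.
\end{lemma}

\begin{proof}
In each case the form is prescribed, consistently, outside a compact set. As in Lemma \ref{lem:exist}, the obstruction to extending it lies in $H^3_c$ of the square of the piece. For a solid torus this group is zero.

For $N$, take $b_i$ dual to a compact $\cL$-valued chain bounded by $K_i$. The form $v_i$ is prescribed on the necks, and by $\om_\infty$ for large $|z|$. The obstruction to extending it lies in $H^3_c(N;\cL)=\Lambda/(t-1)$. It is the total flux, which vanishes.

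By \eqref{eq:van} and the exact sequence of $L\subset X_0$, the modules $H^1_c(N;\cL)$ and $H^2_c(N;\cL)$ are free. The first has basis $d\rho_i$, where $\rho_i$ is a cutoff function equal to $1$ far down the $i$th neck. By the K\"unneth formula, the obstruction for $\om_N$ is represented by the odd part of $\sum_id\rho_i\boxtimes\mu_i$, where the $\mu_i$ are closed compactly supported $2$-forms. We remove it by subtracting the odd part of $\sum_i\rho_i\boxtimes\mu_i$. This only changes each $v_i$ by a compactly supported form.
\end{proof}

We fix $\om_V$ and $\om_{V'}$ once and for all. On each piece, we form the series of integrals over graphs that may have free legs, but no struts. A free leg carries a $1$-form, evaluated at the adjacent vertex. We obtain:
\begin{itemize}
\item $Z_V$, for $V$ with its core as skeleton, where free legs carry $a$;
\item $Z_{V'}$, for $V'$ with no skeleton, where free legs carry $b$;
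\item $Z_N$, for $N$ with skeleton $L'$, where free legs of color $x_i$ carry $b_i$.
\end{itemize}
We include the factors $e^{\tw c/2}$ on all skeleton components. The proof below shows that the integrands have compact support.

\subsection{The gluing formula}
\begin{proposition}\label{prop:glue}
There are unbeaded series $\phi,\phi_0$ in one color, without struts and independent of the link, such that
\begin{align}
\I_L\hat Z(X_0,L\cup L')&=\int\phi_0(x_1)\cdots\phi_0(x_m)\,\Psi,\label{eq:g0}\\
\hat Z(X_L,L')&=e^{3(n_+-n_-)\beta}\int\phi(x_1)\cdots\phi(x_m)\,\Psi.\label{eq:g1}
\end{align}
Here the components of $L'$ are closed, and
$$\Psi=e^{-P(X_0,\nabla)\beta}\exp\big(\hh\textstyle\sum A_{ij}x_ix_j\big)\,Z_N .$$
\end{proposition}

\begin{proof}
Attach copies $V_i$ of $V$ to $N$, so that the necks overlap in $\T\times[0,\ell]$. We get a propagator on $X_0$ as follows. It is $\om_N$ on $N\times N$. It is $\delta_{ij}\om_V+A_{ij}\,a\boxtimes a$ on $V_i\times V_j$. It is $a\boxtimes b_i+v_i(q)$ when $p\in V_i$ is separated from $q$ by a unit length of neck.

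Consider a graph with $r<\ell-1$ vertices. Along each neck, group the heights of the vertices, together with $0$ and $\ell$, into clusters separated by gaps longer than $1$. Then $0$ and $\ell$ lie in different clusters. If there is a third cluster, the vector field that translates it along the neck annihilates every edge form, and the integrand vanishes. The same argument bounds the supports for the three pieces.

Thus the vertices split into sets $S_i$ near the cores and a set in $N$, and the domain of integration is a product. The coordinates of $S_i$ are as many as its half-edges. An edge leaving $S_i$ has degree at most one in these coordinates. So each such edge must have degree exactly one, and the terms $v_i$ drop out.

Cut all edges that carry $a\boxtimes b_i$ or $A_{ij}\,a\boxtimes a$. This respects the orientation by half-edges. Fubini's theorem gives, in any fixed range of degrees,
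$$\hat Z(X_0,L\cup L')=\Big\langle\prod_iZ_{V_i},\ \Psi\Big\rangle .$$

The series $Z_V$ is group-like. The integral of $a$ over the core is $1$. The self-linking integral of the framed core is $0$, as one sees by pushing the parallel into the neck. Hence pairing with $Z_V$ equals $\chi\circ P_V$ for a differential operator $P_V$. Let $P$ be the composition of $P_V$ with $\chi^{-1}(\nu\#\chi(\cdot))$. Then (G1) gives \eqref{eq:g0}, with $\phi_0=P^\flat$.

For $X_L$, we replace $\om_N$ by
$$\om_N'=\om_N-\sum_{j,l}(A^{-1})_{jl}\ \bar b_j\boxtimes b_l .$$
On the $i$th neck, $\sum_j(A^{-1})_{jl}\bar b_j=(A^{-1})_{il}\,b+\delta_{il}\,a$. Therefore
$$\om_N'=\delta_{ij}(\om_\T-a\boxtimes b-b\boxtimes a)-(A^{-1})_{ij}\,b\boxtimes b$$
for $p,q$ in the necks $i,j$, and
$$\om_N'=-\sum_l(A^{-1})_{il}\,b\boxtimes b_l+v_i(q)$$
for $s_i(q)\ge s_i(p)+1$. These expressions ext end over the copies of $V'$, by means of $\om_{V'}$. They define a propagator on $X_L$.

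The same cluster argument applies. All free legs of $\prod_iZ_{V'}(x_i)\cdot Z_N$ are now glued in pairs with beads $-A^{-1}$, whichever pieces they belong to. This is the Gaussian integral.

Finally, the trace of the surgery is a product over the compact part of $N$, together with $m$ copies of one standard piece. Its signature is $n_+-n_-$. Hence
$$P(X_L,\nabla')=P(X_0,\nabla)+mp_0-3(n_+-n_-)$$
for a constant $p_0$. This proves \eqref{eq:g1}, with $\phi=e^{-p_0\beta}Z_{V'}$.
\end{proof}

\section{Rigidity of the surgery formula}\label{sec:rigid}
The series $\phi$ and $\phi_0$ depend on our choices, and we do not know either of them. In this Section we show that their ratio is determined by surgeries that leave $X_0$ unchanged.

\begin{theorem}\label{th:rigid}
For $\eps=\pm1$, one has $e^{3\eps\beta}\phi=C_\eps^{-1}\phi_0$.
\end{theorem}

\begin{proof}
Let $L$ be an $\eps$-framed unknot in a ball of $X_0$, and let $L'$ be its zero-framed meridian. We use the colors $x$ and $y$ for $L$ and $L'$, and we set $t=1$ throughout. Then $X_L\cong X_0$, and $L'$ becomes an unknot $O$ with framing $-\eps$.

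For a link in a ball, $\cl\ZKo(T)$ closes up to the Kontsevich integral of the link, by cyclicity of the trace. Unbeaded Gaussian integration depends only on this closure \cite[Proposition 2.2]{BL}. Invariance of the \AA rhus integral under blowing down \cite{LMO,BGRT} says that $\ZKo(O)=C_\eps^{-1}\I_L\ZKo(L\cup L')$. Apply Proposition \ref{prop:solid} to both sides, and then Proposition \ref{prop:glue}. We find
$$\int\psi\,\Psi=0,\qquad \psi=e^{3\eps\beta}\phi-C_\eps^{-1}\phi_0 .$$

Now $\chi_y^{-1}\Psi$ is $\exp(\frac\eps2xx+xy)$, plus terms with trivalent vertices. Suppose $\psi\ne0$, and let $\psi_r$ be its part with the least number $r$ of trivalent vertices. This is a finite sum, since $\psi$ has no struts. The part of $\chi_y^{-1}\int\psi\Psi$ with $r$ trivalent vertices is
$$\exp(-\tfrac\eps2yy)\,\big(\psi_r(-\eps y)+\cdots\big),$$
where the dots are obtained from $\psi_r$ by gluing pairs of legs. The terms of $\psi_r$ with the most legs cannot cancel. This is a contradiction.
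\end{proof}

\begin{proof}[Proof of Theorem D]
Take $L'=\emptyset$ in \eqref{eq:g1}. Apply Theorem \ref{th:rigid} to $n_+$ of the factors $\phi$ with $\eps=1$, and to the other $n_-$ with $\eps=-1$. By \eqref{eq:g0},
$$\ZLe(R,K)=C_+^{-n_+}C_-^{-n_-}\,\I_L\hat Z(X_0,L).$$
Now use Proposition \ref{prop:solid}.
\end{proof}

\section{Lescop's conjecture}\label{sec:compare}
Theorem D differs from \eqref{eq:kr} only by the absence of $\nu^{(k)}$. In this Section we move that factor through the integral.

\subsection{Proof of Theorem A}
Words in $\Lambda$ and $h$ describe an edge with beads and with $h$-legs attached to it. Note that $t$ and $h$ do not commute. Since $\Delta(te^h)=\Delta(t)+O(h)$ is invertible, $t\mapsto te^h$ extends to a ring homomorphism from $\Lambda$ to series of such words. Both $t$ and $e^h$ can be pushed through a vertex. So the substitution $Y\mapsto Y(te^h)$ is well defined on diagrams.

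Let $G=\chi^{-1}(\nu\#\cl\ZKo(T))$. Since $\nu=\chi\Om$, the cable $\nu^{(k)}$ is obtained by placing $e^{\pm h}$ on each of the $k$ strands, according to its direction, and pairing with $\Om$. In $\cl$, this replaces each bead $t^{\pm1}$ by $(te^h)^{\pm1}$. Gluing $h$-legs commutes with gluing $x_i$-legs. Thus \eqref{eq:kr} becomes
$$\ZKr=C_+^{-n_+}C_-^{-n_-}\Big\langle\Om,\ \int G(te^h)\Big\rangle_h .$$

Put $B=A(te^h)-A(t)$. The part of $G(te^h)$ without struts is $\exp(\frac12\sum B_{ij}x_ix_j)\,G^\circ(te^h)$. In the integral, the factors $B$ are strung into chains and into closed cycles. The chains sum to
$$-A^{-1}+A^{-1}BA^{-1}-\cdots=-A(te^h)^{-1},$$
and the connected cycles sum to $\sum_{j\ge1}\frac1{2j}\wh\tr(-A^{-1}B)^j$. Hence
$$\int G(te^h)=\exp\Big(-\hh\wh\tr\log\big(A(t)^{-1}A(te^h)\big)\Big)\,\Big(\int G\Big)(te^h).$$

By cyclicity of the wheel, $M\mapsto\wh\tr\log(M(t)^{-1}M(te^h))$ is a homomorphism from $GL_m(\Lambda)$ to an abelian group. It vanishes on elementary matrices. Since $\Lambda$ is Euclidean, it factors through the determinant. So we may replace $A$ by $\Delta$. Theorem D now gives $\ZKr=\mathsf D_\Delta\ZLe$. \qed

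\subsection{Proof of Theorem B}
Each non-constant term of $\Om$ in \eqref{eq:D} adds at least four vertices. So $\mathsf D_\Delta-1$ raises the degree by at least two, and $\mathsf D_\Delta$ is invertible on every truncation. This proves the first two claims.

For $R=S^3$, the value of $\ZKr$ at $t=1$ is $1$, by \eqref{eq:hair}. We have $b_2=\frac1{48}$ and $\log\Delta(e^h)=\frac12\Delta''(1)h^2+\cdots$. Theorem A therefore shows that the degree two part of $\ZLe$ at $t=1$ is
$$\frac{\Delta''(1)}{192}\,\langle w_2,w_2\rangle .$$
The $\mathfrak{sl}_2$ weight system shows that $\langle w_2,w_2\rangle\ne0$. \qed

\subsection{Proof of Theorem C}
Put $F(y)=\exp(-\frac12\wh\log\Delta(e^y))\,\ZLe(e^y)$. For a diagram $D$ on an interval $y$, possibly with free legs of other colors, let $\hat F(D)=\langle F,\chi_y^{-1}D\rangle_y$. Since $F$ is unbeaded and has a single color, it is invariant. So $\hat F(D)$ depends only on the closure of the interval.

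Substitute $t=e^x$ in Theorem A, and use the additivity of $\wh\log$. Writing $e^x$ also for $\chi_y(e^{xy})$, we obtain
$$\exp\big(-\hh\wh\log\Delta(e^x)\big)\,\ZKr(e^x)
=\big\langle\Om,\,F(\log(e^xe^h))\big\rangle_h=\hat F(e^x\#\nu).$$
Multiply by $\Om(x)$, and note that $\Om(x)\,e^x=\Upsilon_y(e^{xy})$. The series $e^{xy}$ is not invariant in $y$, but Proposition \ref{prop:duflo} applies to it. Together with \eqref{eq:hair} and \eqref{eq:nu}, it gives
$$\langle\Om,\Om\rangle\,\chi^{-1}Z(R,K)=\hat F\big(\Upsilon_y(\Om(y)e^{xy})\big)
=\big\langle\Om F,\ \Om(y)e^{xy}\big\rangle_y=\partial_\Om(\Om F).$$
Applying $\chi$ completes the proof. \qed

\appendix
\section{Proof of Proposition \ref{prop:anom}}
Equivariant propagators were used to study framing anomalies by Khoroshkin--Willwacher \cite{KW}. The following lemma is an equivariant form of an identity of Balduf--Gaiotto \cite{BG}, which is related to Kontsevich's vanishing lemma. It says that the Chern--Weil forms of a certain connection vanish.

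\begin{lemma}\label{lem:gauss}
Let $l_1,\dots,l_r$ be real linear forms that span the dual of $\R^k$. For $s\in(0,\infty)^r$ and $z\in\C^k$, put $w_e=s_el_e(z)$. Then, for real $\xi\neq0$, the fiber integral
$$\int_{z\in\C^k}\ \prod_e e^{-|w_e|^2}\big(\xi+\tfrac i2\,dw_e\,d\bar w_e\big)$$
is the constant function $\pi^k\xi^{r-k}$ on $(0,\infty)^r$. It has no component of positive degree.
\end{lemma}

\begin{proof}
The integrand is $\xi^r\exp\sum_e(-|w_e|^2+\frac i{2\xi}dw_e\,d\bar w_e)$. Let
$$H=\sum s_e^2\,l_e^Tl_e,\qquad \vartheta=\hh H^{-1}dH,\qquad Dz=dz+\vartheta z .$$
The matrix $H$ is positive definite, and $\sum|w_e|^2=z^TH\bar z$. Since $ds_e\,ds_e=0$,
$$\sum_e dw_e\,d\bar w_e=dz^TH\,d\bar z+\hh\,dz^TdH\,\bar z+\hh\,z^TdH\,d\bar z
=(Dz)^TH\,D\bar z-z^TH\vartheta^2\bar z .$$
The fiber integral selects the $k$th power of $(Dz)^TH\,D\bar z$. This contributes $\xi^{-k}\det H$ times Lebesgue measure. The remaining Gaussian integral is $\pi^k/\det\big(H(1+\frac i{2\xi}\vartheta^2)\big)$.

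Since $\vartheta$ is a matrix of $1$-forms, $\tr\vartheta^{2j}=0$ for $j\ge1$. Hence $\det(1+\frac i{2\xi}\vartheta^2)=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:anom}]
Let $\Gamma$ be a connected loopless graph of degree $n\ge2$, with a non-empty ordered set of legs. For $y\in S^2$, let $Q_y(\Gamma)$ be the compactified space of its configurations in $\R^3$ with the legs in order on the line $\R y$, modulo dilations and translations along the line. The form in question is
$$\alpha_n=\sum_\Gamma\frac{[\Gamma]}{|\operatorname{Aut}\Gamma|}\int_{Q_y(\Gamma)}\bigwedge_e\eta_e ,$$
where $\eta$ is the equivariant round form. It has equivariant degree $2$. By invariance, it is a combination of the area form and of the function $\langle\xi,y\rangle$.

We first check that $\alpha_n$ is equivariantly closed, by Stokes' theorem. The faces are as in the proof of Proposition \ref{prop:var}, and case (iv) does not occur. The cancellations in case (i) stay within connected graphs, with one exception: an STU move may disconnect the graph. On the corresponding face, one of the two parts can be dilated independently about the collision point. So that face contributes zero.

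It thus suffices to show that the coefficient of $\langle\xi,y\rangle$ vanishes. Take $y$ and $\xi$ vertical. Then $\eta=\frac1{4\pi}(\text{area}+\xi\,x_3/|x|)$, where $\xi$ is now a real number. Up to a sign convention, this form is the integral over $s\in(0,\infty)$ of the pull-back, under $(s,x)\mapsto sx$, of
$$\pi^{-3/2}\,e^{-|x|^2}\,(dx_1dx_2+\xi/2)\,dx_3 .$$
Introduce such a parameter $s_e$ for each of the $r$ edges. The resulting integral over $Q_y(\Gamma)\times(0,\infty)^r$ converges absolutely. To see this, rescale $s_e$ by the length of $e$, and use the compactness of $Q_y(\Gamma)$.

Up to a null set, a point of $Q_y(\Gamma)$ is given by the horizontal positions $z\in\C^k$ of the trivalent vertices, and by the heights of all vertices. Modulo translation and scaling, the heights range over an open subset $D$ of a sphere of dimension $2n-2$. The horizontal edge vectors are real linear forms in $z$. They span the dual space, because $\Gamma$ is connected and has a leg.

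By Lemma \ref{lem:gauss}, the integral over $z$ gives a constant. What remains is the form $\prod_ee^{-s_e^2u_e^2}\,d(s_eu_e)$, where $u_e$ is the height of the edge $e$. It has degree $r$, while $D\times(0,\infty)^r$ has dimension $r+2n-2>r$. So the integral is zero.
\end{proof}

\end{document}
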